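\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage[margin = 1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\eps}{\varepsilon}

\title{A proof of the positive graph conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is positive if its homomorphism density in every graph with real edge weights is non-negative. We prove the positive graph conjecture of Antol\'in Camarena, Cs\'oka, Hubai, Lippner and Lov\'asz: every positive graph consists of two copies of one graph, identified along an independent set. We also prove the extension to hypergraphs conjectured by Sidorenko and, more generally, show that every non-trivial linear inequality between densities that holds for all real weights involves a graph of this form. As applications, we show that tight cycles and grids of every uniformity $r\geq 3$ fail to be Sidorenko, extending results of Conlon, Lee and Versteegen for odd $r$, and that the stable involutions of a connected norming graph generate an edge-transitive group. The proof is an induction on the number of vertices that combines convex duality with complex tensor powers.
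\end{abstract}

\section{Introduction}

A \emph{kernel} is a bounded symmetric measurable function $W:[0,1]^2\to\RR$, and the \emph{homomorphism density} of a graph $H$ in $W$ is
\[
t_H(W)=\int_{[0,1]^{V(H)}}\prod_{uv\in E(H)}W(x_u,x_v)\,dx .
\]
Since kernels may change sign, so may this integral. Lov\'asz~\cite{L08} asked for a description of the \emph{positive} graphs, those for which $t_H(W)\geq 0$ for every kernel $W$.

There is one evident reason for a graph to be positive. An automorphism $\phi$ of $H$ with $\phi^2=\mathrm{id}$ is a \emph{stable involution} if $V(H)$ splits into three possibly empty sets $L$, $R$ and $S$ such that $\phi$ exchanges $L$ and $R$ and fixes each vertex of $S$, no edge lies inside $S$, and no edge meets both $L$ and $R$. Once the variables indexed by $S$ are fixed, the remaining integral is then a square, so $H$ is positive. Antol\'in Camarena, Cs\'oka, Hubai, Lippner and Lov\'asz~\cite{ACHLL} conjectured that there is no other reason.

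\begin{conjecture}[The positive graph conjecture]\label{conj:pgc}
Every positive graph has a stable involution.
\end{conjecture}

The authors of~\cite{ACHLL} proved this for trees and, with computer assistance, for all but one of the graphs with at most ten vertices. Sidorenko~\cite{Sid22} showed that a hypergraph of odd uniformity is positive exactly when its incidence graph is, and deduced that the $1$-subdivision of $K_{r,r}$ is not positive for odd $r\geq3$. Conlon, Lee and Versteegen~\cite{CLV} established a general consequence of the conjecture, namely, that a connected graph in which all degrees are odd cannot be positive. Most recently, Garbe and Wei~\cite{GW} determined which words in matrices and their transposes always have non-negative trace, which settles the analogous problem for cycles with coloured and directed edges.

We prove Conjecture~\ref{conj:pgc} in full, together with its extension to $r$-uniform hypergraphs, or $r$-graphs, proposed by Sidorenko~\cite[Conjecture~3.1]{Sid22}. An \emph{$r$-kernel} is a bounded symmetric measurable function $W:[0,1]^r\to\RR$, and $t_\HH(W)$ is the integral of $\prod_{e\in E(\HH)}W((x_v)_{v\in e})$ over $[0,1]^{V(\HH)}$. The definitions of positivity and of stable involutions apply to $r$-graphs without change.

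\begin{theorem}\label{thm:main}
For every $r\geq 2$, an $r$-graph is positive if and only if it has a stable involution.
\end{theorem}

Our induction forces us to consider linear combinations of densities, and so it proves more. Blekherman, Raymond and Wei~\cite{BRW} showed that it is undecidable whether such a combination is non-negative on all kernels. Nevertheless, every valid inequality obeys a simple necessary condition.

\begin{theorem}\label{thm:linear}
Let $\HH_1,\dots,\HH_k$, $k\geq1$, be pairwise non-isomorphic $r$-graphs without isolated vertices and let $\alpha_1,\dots,\alpha_k$ be non-zero reals. If $\sum_i\alpha_it_{\HH_i}(W)\geq 0$ for every $r$-kernel $W$, then some $\HH_i$ with $\alpha_i>0$ has a stable involution.
\end{theorem}

The idea of the proof is as follows. Let $H$ be a connected graph with no stable involution. We look for kernels $W$ and $U$ such that placing $U$ on \emph{any} two edges of $H$ and $W$ on the rest gives a negative density. Given such a pair, normalised suitably, $H$ has negative density in the real part of $e^{i\theta}(W+i\eps U)^{\otimes \ell}$ for an appropriate $\theta$, small $\eps$ and large $\ell$. If there is no such pair, then convex duality yields a valid inequality that is quadratic in $U$. Quadratic inequalities are rigid enough that one can remove a vertex from each of their terms and apply induction.

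We give two applications. An $r$-graph $\HH$ is \emph{Sidorenko} if $t_\HH(W)\geq t_{\K_r}(W)^{e(\HH)}$ for all non-negative $r$-kernels $W$, where $\K_r$ is a single edge. Conlon, Lee and Sidorenko~\cite{CLS} showed that, for an $r$-partite $r$-graph, failure of this property gives a polynomial improvement over the deletion bound for the extremal number. The \emph{tight cycle} $\C^{(r)}_\ell$ has as its edges all sets of $r$ consecutive elements of $\mathbb{Z}/\ell\mathbb{Z}$, and the \emph{grid} $\G_r$ has as its edges the rows and columns of $[r]^2$. For odd $r$, neither is Sidorenko~\cite{CLS,CLV}. Conlon, Lee and Versteegen observed that the same would follow for even $r\geq 4$ if these hypergraphs were known not to be positive, and they left this as an open problem. Theorem~\ref{thm:main} solves it.

\begin{theorem}\label{thm:sid}
If $\ell>r\geq 3$, then $\C_\ell^{(r)}$ and $\G_r$ are neither positive nor Sidorenko.
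\end{theorem}

A graph $H$ is \emph{norming} if $\|W\|_H:=|t_H(W)|^{1/e(H)}$ is a norm on the space of kernels. It was asked in~\cite{ACHLL} whether Conjecture~\ref{conj:pgc} holds at least for these graphs. Conlon and Lee~\cite[Conjecture~6.3]{CL17} made the stronger conjecture that norming graphs are characterised by being edge-transitive under the group generated by their stable involutions (see also~\cite{LS}). We prove that this condition is necessary, though we do not address its sufficiency.

\begin{theorem}\label{thm:norming}
If $H$ is a connected norming graph, then the group generated by the stable involutions of $H$ acts transitively on $E(H)$.
\end{theorem}

\section{Stable involutions in positive graphs}

Removing vertices from a graph will leave behind edges of different sizes and kinds. We therefore begin by setting up a class of objects that is closed under the operations we need. The formalism is a variant of the algebra of quantum graphs~\cite{FLS,L12}.

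\subsection{Structures and models}

A \emph{signature} $\Sigma$ is a finite set of symbols, each symbol $s$ having an \emph{arity} $k(s)\geq 0$. A \emph{structure} $F$ over $\Sigma$ consists of finite, possibly empty, sets $V(F)$ of vertices and $E(F)$ of edges, where each edge $e$ carries a symbol $s(e)\in\Sigma$ and an ordered $k(s(e))$-tuple of vertices. An edge with symbol $s$ is an \emph{$s$-edge}. A tuple may repeat a vertex, and different edges may have the same symbol and tuple. Isomorphisms must preserve symbols and tuples. A structure is \emph{connected} if its vertex-edge incidence graph is non-empty and connected. In particular, an edge of arity zero is a component by itself.

A \emph{model} $M$ of $\Sigma$ consists of a non-empty finite set $X$, weights $\mu:X\to(0,\infty)$ and a function $W_s:X^{k(s)}\to\RR$ for each $s\in\Sigma$. These functions need not be symmetric, and if $k(s)=0$, then $W_s$ is a real number. We set
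\[
Z_F(M)=\sum_{x\in X^{V(F)}}\ \prod_{v\in V(F)}\mu(x_v)\prod_{e\in E(F)}W_{s(e)}(x_e),
\]
where $x_e$ is the image under $x$ of the tuple of $e$. This is multiplicative over the components of $F$, and it equals $1$ for the empty structure.

The \emph{sum} $M\oplus M'$ of two models is defined on the disjoint union $X\sqcup X'$ with the inherited weights. For $k(s)\geq1$, its function for $s$ equals $W_s$ on tuples from $X$, equals $W'_s$ on tuples from $X'$ and vanishes elsewhere. For $k(s)=0$, it is $W_s+W_s'$. Thus,
\begin{equation}\label{eq:add}
Z_F(M\oplus M')=Z_F(M)+Z_F(M')\qquad\text{for every connected }F.
\end{equation}

A \emph{quantum structure} is a finite formal real linear combination $P=\sum_F\lambda_FF$ of pairwise non-isomorphic structures over a common signature. Its \emph{terms} are those $F$ with $\lambda_F\neq0$, and its \emph{order} is the largest number of vertices in a term. We put $Z_P=\sum_F\lambda_FZ_F$ and write $P\geq0$ if $Z_P(M)\geq0$ for every model $M$. The following is a version of the standard linear independence of homomorphism functions (see~\cite{ELS,L12}).

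\begin{lemma}\label{lem:indep}
Let $P\neq 0$ have order at most $n$ and let $X$ be a non-empty finite set with $|X|\geq n$. Then, on models with ground set $X$, $Z_P$ is a non-zero polynomial in the values of $\mu$ and the $W_s$.
\end{lemma}

\begin{proof}
Take a term $F$ and an injective $x\in X^{V(F)}$, and consider the monomial that $x$ contributes to $Z_F$. Suppose that some $x'\in X^{V(F')}$ contributes the same monomial to $Z_{F'}$. The $\mu$-factors show that $x'$ is a bijection onto the image of $x$, and the remaining factors then show that $F'\cong F$. Hence, the coefficient of this monomial in $Z_P$ is a positive integer multiple of $\lambda_F$.
\end{proof}

Given a structure $A$ and a set $S\subseteq V(A)$, let $A^2_S$ be obtained from two disjoint copies of $A$ by identifying the two copies of each vertex in $S$. Edges are never identified. A structure isomorphic to some $A_S^2$ is called a \emph{square}. Summing first over the vertices outside $S$ shows that $A_S^2\geq0$. Note that edgeless structures are squares, that a disjoint union of squares is a square and that the disjoint union of two copies of any structure is a square. Our aim is the following result.

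\begin{theorem}\label{thm:structures}
If $P$ is a non-zero quantum structure with $P\geq0$, then some square has a positive coefficient in $P$.
\end{theorem}

The sign of the coefficient will be easy to recover at the end, so we prove the following statement by induction on $n$, starting from the vacuous case $n=-1$.

\begin{quote}
$\Sq(n)$: Over any signature, every non-zero quantum structure $P\geq0$ of order at most $n$ has a term which is a square.
\end{quote}

\subsection{Quadratic inequalities}

We first carry out the induction step for inequalities that are quadratic in one of the functions. We will twice use the following consequence of the Cauchy--Schwarz inequality: a non-zero positive semidefinite form on a direct sum of vector spaces is non-zero on at least one summand.

We also need notation for deleting a vertex while remembering where it was. Let $\Sigma^*$ be the signature that has a symbol $(s,I)$ of arity $k(s)-|I|$ for each $s\in\Sigma$ and $I\subseteq[k(s)]$. If $e$ is an edge of $F$ and $u$ is a vertex, the \emph{reduction of $e$ at $u$} is the edge with symbol $(s(e),I)$, where $I$ is the set of positions at which $u$ occurs in $e$, whose tuple is that of $e$ with these positions deleted. Deleting $u$ and reducing every edge at $u$ gives a structure $F/u$ over $\Sigma^*$, from which $F$ can be recovered.

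\begin{lemma}\label{lem:quadratic}
Assume $\Sq(n-1)$. Let $P\geq0$ be a non-zero quantum structure of order at most $n$ and suppose that there is a symbol $\psi$ of positive arity such that every term of $P$ has exactly two $\psi$-edges. Then some term of $P$ is a square.
\end{lemma}

\begin{proof}
Write $P=\sum_F\lambda_FF$ and call the first entries of the two $\psi$-edges of a term its \emph{roots}.

\medskip
\noindent\textbf{Case 1: the two roots coincide in some term.}
Let $P'=\sum\lambda_F\,(F/u_F)$, where the sum is over those terms $F$ whose roots coincide and $u_F$ is the common root. Since $F/u_F$ determines $F$, we have $P'\neq0$.

Given a model $M^*$ of $\Sigma^*$ on a set $X$, define a model $M_\eps$ of $\Sigma$ on $X\cup\{*\}$ as follows. The new point $*$ has weight $\eps$. On a tuple in which $*$ occupies exactly the positions $I$, the function $W_s$ is given by applying $W_{(s,I)}$ to the other entries, except that we set $W_\psi$ to zero on all tuples not starting with $*$. Only maps sending both roots to $*$ contribute to $Z_P(M_\eps)$, and those sending two or more vertices to $*$ contribute $O(\eps^2)$. Therefore,
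\[
0\leq Z_P(M_\eps)=\eps Z_{P'}(M^*)+O(\eps^2),
\]
so $P'\geq0$. By $\Sq(n-1)$, some $F/u_F$ is a square $A_S^2$. Add a new vertex $u$ to $A$ and turn each $(s,I)$-edge into an $s$-edge by inserting $u$ at the positions $I$. If $B$ is the resulting structure, then $F\cong B^2_{S\cup\{u\}}$, as required.

\medskip
\noindent\textbf{Case 2: the two roots are distinct in every term.}
Let $\mathcal{R}$ be the set of triples $(F,u,v)$, where $F$ is a term and $(u,v)$ is either of the two orderings of its roots. Take a model $M$ on $X$ and a finite set $Y$ disjoint from $X$, and extend each $W_s$ arbitrarily to $(X\cup Y)^{k(s)}$. For $y,z\in Y$, put
\[
K(y,z)=\sum_{(F,u,v)\in\mathcal{R}}\lambda_F\sum_x\ \prod_{w\neq u,v}\mu(x_w)\prod_{e\in E(F)}W_{s(e)}(x_e),
\]
where the inner sum is over all maps $x$ with $x_u=y$, $x_v=z$ and $x_w\in X$ for every other vertex $w$. The matrix $K$ is symmetric. It is also positive semidefinite. Indeed, let $c:X\cup Y\to\RR$ vanish on $X$, give each point of $Y$ weight $\eps$ and multiply $W_\psi$ by the value of $c$ at its first argument. In the resulting model on $X\cup Y$, the value of $Z_P$ is
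\[
\frac{\eps^2}{2}\sum_{y,z\in Y}c(y)c(z)K(y,z)+O(\eps^3),
\]
and this must be non-negative for all $\eps>0$.

We claim that no edge of any term contains both roots. Take $|X|\geq n$ and $y\neq z$, and view $K(y,z)$ as a polynomial in the values of $\mu$ and the extended $W_s$. As in Lemma~\ref{lem:indep}, the monomial contributed by a triple $(F,u,v)$ and an injective map $x$ determines $F$ up to isomorphism, so its coefficient is a positive integer multiple of $\lambda_F$. In particular,
\begin{equation}\label{eq:Knonzero}
K(y,z)\text{ is not the zero polynomial.}
\end{equation}
If some edge of $F$ contains both $u$ and $v$, then this monomial involves a variable $W_s(\mathbf{a})$ for which the tuple $\mathbf{a}$ contains both $y$ and $z$. No such variable occurs in $K(y,y)$ or $K(z,z)$. Fixing the other variables generically and letting this one tend to infinity then violates $K(y,z)^2\leq K(y,y)K(z,z)$. This proves the claim.

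We will now merge all the edges at each root into a single edge. Let $T$ be the set of symbols $(s,I)\in\Sigma^*$ with $I\neq\emptyset$. The \emph{type} $\tau(u)$ of a root $u$ is the multiset of symbols from $T$ obtained by reducing at $u$ each edge that contains $u$. For each of the finitely many types $\tau$ that occur, fix a listing $t_1,\dots,t_d$ of its elements, set $k(\tau)=\sum_jk(t_j)$ and regard each $k(\tau)$-tuple as a sequence $\mathbf{a}=(\mathbf{a}_1,\dots,\mathbf{a}_d)$ of blocks, where $\mathbf{a}_j$ has length $k(t_j)$. Let $\Gamma_\tau$ be the group of permutations $\gamma$ of $[d]$ with $t_{\gamma(j)}=t_j$ for all $j$, acting on such tuples by permuting the blocks. Let $\VV_\tau$ be the space of $\Gamma_\tau$-invariant functions $X^{k(\tau)}\to\RR$ and let $\VV=\bigoplus_\tau\VV_\tau$.

Each family $f=(f_t)_{t\in T}$ of functions $f_t:X^{k(t)}\to\RR$ defines a vector $\widehat f\in\VV$ by
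\[
\widehat f_\tau(\mathbf{a})=\prod_{j=1}^d f_{t_j}(\mathbf{a}_j).
\]
These vectors span $\VV$. This is the familiar fact, also used in~\cite{Sid22}, that symmetric tensors are spanned by powers. To verify it, note that as $\tau$ runs over the types and $\mathbf{a}$ over representatives of the $\Gamma_\tau$-orbits, the expressions $\widehat f_\tau(\mathbf{a})$ are distinct monomials in the values of the $f_t$. Hence, no non-zero linear functional on $\VV$ vanishes on every $\widehat f$.

For $(F,u,v)\in\mathcal{R}$, let $\mathbf{p}(u)$ be the concatenation of the tuples of the edges containing $u$, each reduced at $u$, in some fixed order that matches the listing of $\tau(u)$. Define $\mathbf{p}(v)$ likewise. By the claim, neither of these tuples contains $u$ or $v$. We may therefore define a bilinear form on $\VV$, depending only on $M$, by
\[
B_M(\Phi,\Phi')=\sum_{(F,u,v)\in\mathcal{R}}\lambda_F\sum_{x\in X^{V(F)\setminus\{u,v\}}}\Phi_{\tau(u)}(x_{\mathbf{p}(u)})\,\Phi'_{\tau(v)}(x_{\mathbf{p}(v)})\prod_{w\neq u,v}\mu(x_w)\prod_{e:\,u,v\notin e}W_{s(e)}(x_e).
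\]
Each $y\in Y$ gives a family $f^y$, where $f^y_{(s,I)}$ is obtained from the extended $W_s$ by placing $y$ at the positions $I$ and points of $X$ elsewhere. Using the claim again, we have
\[
K(y,z)=B_M\big(\widehat{f^y},\widehat{f^z}\big)\qquad\text{for all }y,z\in Y.
\]
The set $Y$ may be as large as we like, and the families $f^y$ can be prescribed arbitrarily and independently, as they involve disjoint sets of values of the extended functions. Since the vectors $\widehat f$ span $\VV$, it follows that $B_M$ is symmetric and positive semidefinite for every $M$. By~\eqref{eq:Knonzero}, it is non-zero for some $M$. We can thus fix a type $\tau$ such that $B_M(\Phi,\Phi)>0$ for some $M$ and some $\Phi\in\VV_\tau$.

Introduce a new symbol $\omega$ of arity $k(\tau)$. If $(F,u,v)\in\mathcal{R}$ has $\tau(u)=\tau(v)=\tau$ and $\gamma,\delta\in\Gamma_\tau$, let $F_{u,v}^{\gamma,\delta}$ be obtained from $F$ by deleting $u$, $v$ and all edges containing either of them, and adding two $\omega$-edges with tuples $\gamma\mathbf{p}(u)$ and $\delta\mathbf{p}(v)$. Let $P'=\sum\lambda_FF_{u,v}^{\gamma,\delta}$, where we sum over all such choices and collect isomorphic terms. If $M'$ is obtained from $M$ by adjoining an arbitrary function $W_\omega$, then
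\[
Z_{P'}(M')=B_M(\Phi,\Phi),\qquad\text{where }\ \Phi=\sum_{\gamma\in\Gamma_\tau}W_\omega\circ\gamma\in\VV_\tau .
\]
Hence, $P'\geq0$. Every element of $\VV_\tau$ has this form, so $P'\neq0$ by the choice of $\tau$.

By $\Sq(n-1)$, some $F_{u,v}^{\gamma,\delta}$ is a square $A_S^2$, where $A$ necessarily has exactly one $\omega$-edge. To \emph{expand} an $\omega$-edge with tuple $(\mathbf{a}_1,\dots,\mathbf{a}_d)$, we delete it, add a new vertex $w$ and, for each $j$, writing $t_j=(s,I)$, add the $s$-edge obtained from $\mathbf{a}_j$ by inserting $w$ at the positions $I$. The result is unchanged if the blocks are first permuted by an element of $\Gamma_\tau$, so expanding both $\omega$-edges of $F_{u,v}^{\gamma,\delta}$ gives back $F$. Therefore, $F\cong (A')_S^2$, where $A'$ is obtained by expanding the $\omega$-edge of $A$.
\end{proof}

\subsection{Connected structures and complex perturbations}

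Let $M$ be a model on $X$. A \emph{perturbation} of $M$ is a family $U=(U_s)_{s\in\Sigma}$ of functions $U_s:X^{k(s)}\to\RR$. We view $(M,U)$ as a model of the signature obtained from $\Sigma$ by adding a copy $s'$ of each symbol $s$, with $U_s$ as the function for $s'$. For $D\subseteq E(F)$, let $F^D$ be the structure obtained from $F$ by changing the symbol of each $e\in D$ from $s(e)$ to $s(e)'$. Thus, $Z_{F^D}(M,U)$ is computed by using $U$ on the edges in $D$ and $W$ on the others. If $F^D$ is a square, then clearly so is $F$.

\begin{lemma}\label{lem:pairs}
Assume $\Sq(n-1)$ and let $\FF$ be a finite family of connected structures with at most $n$ vertices each, none of which is a square. Then there are a model $M$ and a perturbation $U$ such that $Z_{F^D}(M,U)<0$ for every $F\in\FF$ and every $D\subseteq E(F)$ with $|D|=2$.
\end{lemma}

\begin{proof}
Let $J$ be the set of all such pairs $(F,D)$, which we may assume is non-empty, and let $\mathcal{Q}\subseteq\RR^J$ be the set of all vectors $(Z_{F^D}(M,U))_{(F,D)\in J}$. By~\eqref{eq:add}, $\mathcal{Q}$ is closed under addition, and scaling $U$ shows that it is closed under multiplication by non-negative reals. So $\mathcal{Q}$ is a convex cone.

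Suppose that $\mathcal{Q}$ misses the open negative orthant. Then there is a non-zero $\kappa\in\RR^J$ with $\kappa\cdot q\geq\kappa\cdot q'$ for all $q\in\mathcal{Q}$ and all $q'$ in this orthant. Taking $q=0$ shows that $\kappa$ has non-negative entries, while letting $q'\to0$ shows that
\[
Q:=\sum_{(F,D)\in J}\kappa_{F,D}F^D\geq0 .
\]
There is no cancellation in this sum, so $Q\neq0$. For each $M$, the map $U\mapsto Z_Q(M,U)$ is a positive semidefinite quadratic form, and by Lemma~\ref{lem:indep} it is non-zero for some $M$. It is therefore non-zero at some $U$ that has only one non-zero component $U_s$.

Let $Q_s$ be the part of $Q$ consisting of those terms with two $s'$-edges. As $Z_{Q_s}$ is obtained from $Z_Q$ by setting the other components of $U$ to zero, we have $Q_s\neq0$ and $Q_s\geq0$. Moreover, $s'$ has positive arity, since it occurs in a connected structure with at least two edges. By Lemma~\ref{lem:quadratic}, some $F^D$ is a square. But then $F$ is a square, a contradiction.
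\end{proof}

We now turn such a perturbation into a negative value. Tensor powers are a standard way of isolating the largest term in a multilinear expansion. They were used for graph norms by Hatami~\cite{H10} and, with complex functions and their conjugates, by Lee and Sidorenko~\cite{LS}. The role of Lemma~\ref{lem:pairs} is to ensure that the largest terms are the two in which all edges receive the same complex function.

\begin{lemma}\label{lem:connected}
Assume $\Sq(n-1)$ and let $P\neq0$ be a quantum structure of order at most $n$ whose terms are all connected and not squares. Then $Z_P$ takes a negative value.
\end{lemma}

\begin{proof}
Write $P=\sum_{F\in\FF}\lambda_FF$, where $\FF$ is the set of terms. We first find $(M,U)$ such that
\begin{enumerate}[(i)]
\item $Z_{F^D}(M,U)<0$ whenever $F\in\FF$ and $|D|=2$;
\item the numbers $Z_F(M)$, $F\in\FF$, are positive and distinct;
\item $Z_{F^D}(M,U)=0$ whenever $F\in\FF$ and $|D|$ is odd.
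\end{enumerate}
Lemma~\ref{lem:pairs} gives (i). Adding a one-point model with weight $1$, all $W_s=1$ and all $U_s=0$ increases each $Z_F(M)$ by one and does not affect (i). We do this until all the $Z_F(M)$ are positive and $|X|\geq n$. By Lemma~\ref{lem:indep}, a small generic change of $M$ then gives (ii) while preserving (i). Finally, we replace $(M,U)$ with $(M,U)\oplus(M,-U)$. By~\eqref{eq:add}, this doubles $Z_{F^D}$ for even $|D|$ and makes it zero for odd $|D|$.

For $\eps>0$, $F\in\FF$ and $\sigma\in\{-1,+1\}^{E(F)}$, let $z_{F,\sigma}$ be defined in the same way as $Z_F(M)$, but with the complex function $W_{s(e)}+i\eps\sigma_eU_{s(e)}$ on each edge $e$. Expanding gives
\[
z_{F,\sigma}=\sum_{D\subseteq E(F)}(i\eps)^{|D|}Z_{F^D}(M,U)\prod_{e\in D}\sigma_e .
\]
By (iii), this is real and $z_{F,-\sigma}=z_{F,\sigma}$. By (i) and (iii),
\[
z_{F,\sigma}=Z_F(M)+\eps^2\sum_{\{e,e'\}}\sigma_e\sigma_{e'}\,\big|Z_{F^{\{e,e'\}}}(M,U)\big|+O(\eps^4),
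\]
where the sum is over all pairs of distinct edges and each absolute value is non-zero. The coefficient of $\eps^2$ is thus maximised precisely when $\sigma$ is constant.

Let $F_0$ be the term for which $Z_F(M)$ is largest and let $m=|E(F_0)|$. As $F_0$ is not a square, $m\geq1$. By (ii) and the last display, we may fix $\eps$ so small that all the $z_{F,\sigma}$ are positive and their maximum $\rho$ is attained exactly when $F=F_0$ and $\sigma$ is one of the two constant vectors.

For $\theta\in\RR$ and $\ell\geq1$, let $M_\ell$ be the model on $X^\ell$ with product weights whose function for $s$ is
\[
e^{i\theta}(W_s+i\eps U_s)^{\otimes\ell}+e^{-i\theta}(W_s-i\eps U_s)^{\otimes\ell}.
\]
Here $g^{\otimes \ell}$ denotes the product of the values of $g$ over the $\ell$ coordinates. The two summands are complex conjugates, so these functions are real and $M_\ell$ is indeed a model. Choosing one of the two summands on each edge and then factorising over the coordinates, we get
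\[
Z_P(M_\ell)=\sum_{F\in\FF}\lambda_F\sum_{\sigma}e^{i\theta\sum_e\sigma_e}z_{F,\sigma}^{\ell}=\big(2\lambda_{F_0}\cos(m\theta)+o(1)\big)\rho^\ell
\]
as $\ell\to\infty$. Take $\theta=\pi/m$ if $\lambda_{F_0}>0$ and $\theta=0$ otherwise. Then $Z_P(M_\ell)<0$ for all large $\ell$.
\end{proof}

\subsection{Completing the induction}

It remains to allow disconnected terms. For a single graph, a reduction to the connected case appears in~\cite{ACHLL}. For linear combinations, we instead use the fact that the values of connected structures fill out an open set, which for graphs is a theorem of Erd\H{o}s, Lov\'asz and Spencer~\cite{ELS}.

\begin{proof}[Proof of Theorem~\ref{thm:structures}]
We first show that $\Sq(n-1)$ implies $\Sq(n)$. Let $P\neq0$ have order at most $n$ and no square term. We must show that $Z_P$ takes a negative value.

List the components of the terms of $P$, up to isomorphism, as $F_1,\dots,F_a,G_1,\dots,G_b$, where the $G_j$ are squares and the $F_j$ are not. Let
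\[
\Theta(M)=\big(Z_{F_1}(M),\dots,Z_{F_a}(M),Z_{G_1}(M),\dots,Z_{G_b}(M)\big)\in\RR^a\times\RR^b .
\]
Then $Z_P=p\circ\Theta$ for a non-zero polynomial $p(y,z)$ whose monomials correspond to the terms of $P$. A term in which every $F_j$ occurs an even number of times would be a square. Thus, $a\geq1$ and each monomial of $p$ has odd degree in some $y_j$, so that
\begin{equation}\label{eq:signs}
\sum_{\eta\in\{-1,+1\}^a}p(\eta_1y_1,\dots,\eta_ay_a,z)=0 .
\end{equation}
Let $\Omega$ be the set of all values of $\Theta$. It suffices to show that $\Omega$ contains an open ball whose centre has the form $(0,z)$. Indeed, $p$ is non-zero at some point of this ball, and by~\eqref{eq:signs} it is then negative at a point obtained from this one by changing signs of $y$-coordinates, which also lies in the ball.

By~\eqref{eq:add}, $\Omega$ is closed under addition. We claim that it contains open balls of arbitrarily large radius. Fix a set $X$ with $n+1$ elements. The models on $X$ form a connected open subset of a Euclidean space, on which $\Theta$ is a polynomial map. The images of the derivatives of $\Theta$ at these models together span $\RR^{a+b}$. Otherwise, some non-trivial linear combination of the coordinates of $\Theta$ would be constant, contradicting Lemma~\ref{lem:indep}, since constants correspond to multiples of the empty structure. Hence, for some $\ell$, the map $(M_1,\dots,M_\ell)\mapsto\sum_j\Theta(M_j)\in\Omega$ has a surjective derivative at some point, so $\Omega$ contains an open ball. Adding this ball to itself repeatedly proves the claim.

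Let $\Omega'$ be the projection of $\Omega$ to $\RR^a$. By Lemma~\ref{lem:connected}, every non-zero linear functional is negative somewhere on $\Omega'$, so the convex cone generated by $\Omega'$ is all of $\RR^a$. There are therefore $w_1,\dots,w_h\in\Omega'$ such that every vector in $\RR^a$ is a non-negative linear combination of them. Rounding the coefficients up to positive integers shows that every point of $\RR^a$ is within distance $R:=\sum_j|w_j|$ of a point of $\Omega'$.

Now take an open ball in $\Omega$ with radius greater than $R$ and centre $(y_0,z_0)$, and choose $(y_1,z_1)\in\Omega$ with $|y_0+y_1|\leq R$. The translate of this ball by $(y_1,z_1)$ lies in $\Omega$ and contains $(0,z_0+z_1)$. This gives the required ball and completes the proof of $\Sq(n)$ for all $n$.

Finally, suppose that $P\neq0$ and $P\geq0$, but no square has a positive coefficient in $P$. Write $P=P_0-P_1$, where $P_0$ has no square term and $P_1$ is a non-negative combination of squares. Then $P_0=P+P_1\geq0$, so $P_0=0$ by what we have just proved. But now $0\leq Z_P=-Z_{P_1}\leq0$, contradicting Lemma~\ref{lem:indep}.
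\end{proof}

We now return to kernels. For later use, we allow the edges to be coloured. If $\HH$ is an edge-coloured $r$-graph and $\mathbf{W}=(W_c)$ consists of one $r$-kernel for each colour, then $t_\HH(\mathbf{W})$ is defined by using $W_c$ on the edges of colour $c$.

\begin{corollary}\label{cor:coloured}
Let $\HH_1,\dots,\HH_k$, $k\geq1$, be pairwise non-isomorphic edge-coloured $r$-graphs, each with $n$ vertices, and let $\alpha_1,\dots,\alpha_k$ be non-zero reals. If $\sum_i\alpha_it_{\HH_i}(\mathbf{W})\geq0$ for all $\mathbf{W}$, then some $\HH_i$ with $\alpha_i>0$ has a colour-preserving stable involution.
\end{corollary}

\begin{proof}
Treat each colour as a symbol of arity $r$ and let $P_i$ be the sum of the $(r!)^{e(\HH_i)}$ structures obtained by ordering the vertices within each edge of $\HH_i$. Different $P_i$ have no terms in common, so $P=\sum_i\alpha_iP_i$ is non-zero.

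Given a model $M$ of total weight $\nu$, divide $[0,1]$ into intervals of lengths $\mu(x)/\nu$, $x\in X$. For each colour $c$, take the $r$-kernel that equals $\sum_{\pi\in S_r}W_c(x_{\pi(1)},\dots,x_{\pi(r)})$ on the product of the intervals for $x_1,\dots,x_r$. If $\mathbf{W}'$ is the family of these kernels, then $Z_{P_i}(M)=\nu^nt_{\HH_i}(\mathbf{W}')$ for each $i$. Hence, $P\geq0$.

By Theorem~\ref{thm:structures}, some term of some $P_i$ with $\alpha_i>0$ is a square $A_S^2$. No edge of $A$ lies inside $S$, since $\HH_i$ has no repeated edges. Exchanging the two copies of $A$ is therefore a colour-preserving stable involution of $\HH_i$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:linear}]
We have already seen that a stable involution implies positivity, and the converse is Corollary~\ref{cor:coloured} with one colour and $k=1$. This proves Theorem~\ref{thm:main}. For Theorem~\ref{thm:linear}, add isolated vertices so that all the $\HH_i$ have the same number of vertices. They remain pairwise non-isomorphic and their densities are unchanged, so Corollary~\ref{cor:coloured} applies. The resulting stable involution restricts to one on the non-isolated vertices.
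\end{proof}

\section{Non-Sidorenko hypergraphs}

To pass from non-positivity to the failure of the Sidorenko property, we use the perturbation argument of Conlon, Lee and Versteegen~\cite[Proposition~3.5]{CLV}. We include an averaged version, which lets us keep the proof of Theorem~\ref{thm:sid} self-contained.

\begin{proposition}\label{prop:perturb}
Let $\HH$ be a non-positive $r$-graph with $m\geq2$ edges. Suppose that $(U_n)$ is a uniformly bounded sequence of random $r$-kernels such that $\EE\,t_\HH(U_n)\to1$ and $\EE\,t_{\HH'}(U_n)\to0$ for each $\HH'\subseteq\HH$ with $0<e(\HH')<m$. Then $\HH$ is not Sidorenko.
\end{proposition}

\begin{proof}
Choose $W$ with $t_\HH(W)<0$. Identifying $[0,1]^2$ with $[0,1]$ as a measure space, we view $U_n\otimes W$ as an $r$-kernel, whose densities are the products of those of $U_n$ and $W$. Fix $\eps>0$ such that $V_n=1+\eps\,U_n\otimes W$ is always non-negative. Expanding over the subsets of $E(\HH)$ gives
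\[
\EE\,t_\HH(V_n)\to1+\eps^mt_\HH(W)<1 .
\]
On the other hand, $\EE[t_{\K_r}(V_n)^m]\geq(\EE\,t_{\K_r}(V_n))^m\to1$ by Jensen's inequality. So, for large $n$, some outcome satisfies $t_\HH(V_n)<t_{\K_r}(V_n)^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sid}]
Given a stable involution $\phi$ with parts $L$, $R$ and $S$, call an edge \emph{left} if it meets $L$ and \emph{right} otherwise. Then $\phi$ exchanges left and right edges, so it fixes no edge, and the intersection of a left edge with a right edge lies in $S$.

Suppose that $\C_\ell^{(r)}$ has a stable involution $\phi$. Some two consecutive edges lie on opposite sides, so, as $r\geq3$, the set $S$ contains two consecutive vertices $j$ and $j+1$. Since $\ell>r$, exactly one edge contains $j$ but not $j+1$. This edge is fixed by $\phi$, a contradiction.

Suppose next that $\G_r$ has a stable involution $\phi$. If edges on opposite sides meet, then $\phi$ exchanges them, because their common vertex is fixed and has degree two. Thus, each edge meets at most one edge on the opposite side. As $\G_r$ is connected, we may assume that some left row meets a right column. All other columns are then left and all other rows are right. But now a right row meets $r-1\geq2$ left columns, a contradiction. By Theorem~\ref{thm:main}, neither $\C_\ell^{(r)}$ nor $\G_r$ is positive.

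For $\G_r$, we follow~\cite[Theorem~3.6]{CLV} and take $U_n(x_1,\dots,x_r)=\prod_i\chi(x_i)$, where $\chi:[0,1]\to\{-1,+1\}$ has mean zero. The density of a subgraph is $1$ if all its degrees are even and $0$ otherwise. Since $\G_r$ is connected and $2$-regular, Proposition~\ref{prop:perturb} applies.

The cycle $\C_{r+1}^{(r)}$ is not $r$-partite, so it has density zero in the complete $r$-partite $r$-kernel and is not Sidorenko. We may therefore assume that $\ell\geq r+2$, in which case two distinct edges share $r-1$ vertices if and only if they are consecutive. Assign independent uniform signs $\xi(T)$ to the $(r-1)$-subsets $T$ of $[n]$. Let $U_n$ be the step function with $n$ equal steps that vanishes on tuples with a repeated index and whose value on an $r$-set $R\subseteq[n]$ is $\sum\xi(T)\xi(T')$, the sum being over unordered pairs of distinct $(r-1)$-subsets of $R$.

For $\HH'\subseteq\C_\ell^{(r)}$, non-injective maps $V(\HH')\to[n]$ contribute $O(1/n)$ to $\EE\,t_{\HH'}(U_n)$. This expectation therefore tends to the number of ways of choosing two distinct $(r-1)$-subsets from each edge of $\HH'$ so that every set is chosen an even number of times. In any such choice, each edge must select its intersections with its two neighbours on the cycle, and both neighbours must belong to $\HH'$. The limit is thus $1$ for the whole cycle and $0$ if $0<e(\HH')<\ell$, so Proposition~\ref{prop:perturb} again applies.
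\end{proof}

\section{Norming graphs}

Given a kernel $W_e$ for each edge $e$ of $H$, write $t_H((W_e)_e)$ for the density in which $e$ receives $W_e$. We use Hatami's generalised H\"older inequality (\cite[Theorem~2.8]{H10}; see~\cite[Section~14.1]{L12} for symmetric kernels), which says that if $H$ is norming, then
\begin{equation}\label{eq:holder}
t_H((W_e)_e)\leq\prod_{e\in E(H)}\|W_e\|_H
\end{equation}
for all kernels $W_e$. Expanding this to second order gives an inequality to which Corollary~\ref{cor:coloured} applies.

\begin{proof}[Proof of Theorem~\ref{thm:norming}]
It suffices to show that, for every non-empty proper subset $A$ of $E(H)$, some stable involution maps an edge in $A$ to an edge outside $A$. Let $\sigma_e=1$ for $e\in A$ and $\sigma_e=-1$ otherwise. For distinct edges $e$ and $e'$, let $H^{e,e'}$ be $H$ with these two edges coloured red and the rest blue, and let $t_{H^{e,e'}}(W,U)$ be its density with $W$ on the blue edges and $U$ on the red ones.

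Given kernels $W$ and $U$, divide $[0,1]$ into three equal intervals. Let $W'$ be the block-diagonal kernel whose blocks are rescaled copies of $W$, $W$ and a constant $c$, and let $U'$ be the block-diagonal kernel with blocks $U$, $-U$ and $0$. Since $H$ is connected, each density in these kernels is $3^{-v(H)}$ times the sum of the corresponding densities in the blocks. Take $c$ large enough that $t_H(W')>0$. Then $t_H(W'+\eps U')=t_H(W'-\eps U')>0$ for small $\eps$, so~\eqref{eq:holder} gives
\[
0\leq t_H(W'+\eps U')-t_H\big((W'+\eps\sigma_eU')_e\big)=4\cdot3^{-v(H)}\eps^2\sum_{e\in A,\ e'\notin A}t_{H^{e,e'}}(W,U)+O(\eps^4).
\]
The sum on the right is therefore non-negative for all $W$ and $U$. After collecting isomorphic terms, Corollary~\ref{cor:coloured} shows that some $H^{e,e'}$ with $e\in A$ and $e'\notin A$ has a colour-preserving stable involution. As a stable involution fixes no edge, it must map $e$ to $e'$.
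\end{proof}

\end{document}
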